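\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\II}{{\rm i}}
\newcommand{\DD}{{\cal D}}
\newcommand{\KK}{{\cal K}}
\newcommand{\WW}{{\cal W}}
\newcommand{\CC}{{\cal C}}
\newcommand{\ee}{{\bf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hfill$\Box$\medskip}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf Density of finite-gap potentials for periodic time-dependent Schr\"odinger operators, using a normal form at large momenta}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
An exact invariant of a time-periodic Schr\"odinger operator is a differential operator in the space coordinate which commutes with it. Invariants of order two, such as those of Ermakov and Lewis, exist only for very special potentials. We show that the potentials having exact invariants become dense once all orders are allowed. More precisely, every smooth real potential which is periodic in time and space is a $C^\infty$-limit of real finite-gap potentials with the same periods. There is no smallness assumption and no arithmetic condition on the periods. This extends to the time-dependent Schr\"odinger operator, which is the Lax operator of the KP-I equation, the approximation theorems known for Hill operators and for the heat operator. The proof closes all but finitely many gaps by a Newton scheme which has no small divisors, although the resonant momenta are dense in the real line.
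\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Consider the Schr\"odinger operator in $(1+1)$ dimensions
\begin{equation}
\DD_V=\II\partial_t+\partial_x^2-V(t,x),
\end{equation}
with a real potential of period $T$ in time. An {\em exact invariant} of $\DD_V$ is a differential operator $I(t)$ in $x$, periodic in $t$, such that $[\DD_V,I]=0$. H. R. Lewis and W. B. Riesenfeld \cite{LewRie} showed how to solve the evolution problem with such an operator: the propagator maps the eigenspaces of $I(0)$ onto those of $I(t)$. J. Unterberger \cite{Unt} combined invariants of order two with the action of the Schr\"odinger-Virasoro group to classify the operators whose potential is at most quadratic in $x$, and to compute their monodromy. As he points out, invariants of order two are rare. The potentials found by H. R. Lewis and P. Leach \cite{LewLea} are, up to a quadratic polynomial in $x$, time-dependent dilates and translates of one fixed profile. How far does the method reach if the order of the invariant is left free?

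For potentials which are also periodic in $x$, this is a basic question of soliton theory, where the potentials with exact invariants are called {\em finite-gap}. For Hill operators $-\partial_x^2+V(x)$ they were singled out by S. Novikov \cite{Nov}, and V. Marchenko and I. Ostrovskii \cite{MarOst} proved that they are dense. I. Krichever \cite{Kri77} constructed their time-dependent analogues from algebraic curves; see \cite{DubNat} for the reality conditions. He then proved in \cite{Kri89} the approximation theorem for the operators $\sigma\partial_t-\partial_x^2+V$ with $\Re\sigma\neq0$. This covers the heat operator and the KP-II equation (see also \cite{FKT}). It leaves out the Schr\"odinger operator, $\Re\sigma=0$, and with it the KP-I equation. As far as we know, the density problem has remained open in that case.

The difficulty is already visible at $V=0$. Let the space period be $2\pi$ and $\omega=2\pi/T$. The Fourier mode $e^{\II nx-\II m\omega t}$ of the potential couples the free waves of momenta $k$ and $k+n$. The coupling is resonant, and opens a gap in the Bloch spectrum, when $k$ equals
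\begin{equation}\label{res}
k_{(n,m)}=\frac{m\omega-n^2}{2n}\qquad(n\neq0).
\end{equation}
For the heat operator the corresponding points form a discrete set. Here they are dense in $\R$, so the gaps cannot be isolated from each other. Moreover, infinitely many gaps join a large momentum to a bounded one, and at bounded momenta the potential is not a small perturbation.

Our main result solves the problem. We call $V$ finite-gap if $\DD_V$ has monic exact invariants, periodic in $t$ and $x$, of every sufficiently large order (see section 1.1).

\medskip
\noindent{\bf Main Theorem}

{\em Let $T>0$ be arbitrary and $\T=(\R/T\Z)\times(\R/2\pi\Z)$. The finite-gap potentials are dense in $C^\infty(\T,\R)$.}
\medskip

In particular, the operators with an exact invariant are dense in the space of {\em all} time-periodic Schr\"odinger operators on the line, on which the Schr\"odinger-Virasoro group acts (Corollary 4.3). It also follows that, for every period, an arbitrarily small change of the potential makes the monodromy on the circle pure point and all Sobolev norms bounded in time (Corollary 4.1). The KAM theorems \cite{DucSto,EliKuk} give stability for small potentials and for a Cantor set of frequencies, and W.-M. Wang \cite{Wan} obtains it for an explicit resonant potential. For a general smooth potential one has the $t^{\eps}$ bound on the Sobolev norms of \cite{Bou,BerMas}. The abundance of invariants has no known classical counterpart. For the Hamiltonian $p^2/2+V(t,x)$, M. Bialy \cite{Bia} shows that a periodic invariant of degree four in $p$ forces $V$ to be a travelling wave.

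The proof rests on three observations.

-- {\em The bounded momenta can be left alone.} We conjugate $\DD_V$ to an operator which is diagonal at large momenta and arbitrary at bounded momenta. We do this by a Newton scheme in which the potential is corrected at each step, in the spirit of J. Moser's counterterms \cite{Mos}.

-- {\em Off the real axis there are no small divisors.} A wave of large momentum $k$ has a different velocity from all the waves to which it is coupled. This makes the linearized equation solvable on two lines parallel to the real $k$-axis, whatever happens at bounded momenta. The same fact gives in section 3 a positive commutator estimate in the sense of E. Mourre \cite{Mou}.

-- {\em The two solutions can be glued, and the defect is a potential.} We use the kernel of the first solution on one side of the diagonal and that of the second on the other side. The jump contributes a multiplication operator, which is the required correction. This device is borrowed from the Gelfand-Levitan formula and the dressing method \cite{ZakSha,Man}. It treats all the resonances (\ref{res}) at once.

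The algebraic curve attached to an approximating potential may be singular. We do not study it, nor the KP-I flow itself.

Section 1 recalls the formal theory of invariants and sets up a symbol calculus. The normal form is constructed in section 2. In section 3 we show that an operator in normal form is finite-gap, which proves the Main Theorem. Section 4 draws the consequences for the monodromy.

{\em Notation:} We set $D=-\II\partial_x$, so that $\DD_0=\II\partial_t-D^2$. Elements of $\Z^2$ are written $\nu=(n,m)$, $\nu'=(n',m')$, and so on, with $|\nu|=|n|+|m|$ and $\ee_\nu=e^{\II nx-\II m\omega t}$. A function $W=\sum W_\nu\ee_\nu$ on $\T$ has {\em zero mean} if $W_\nu=0$ whenever $n=0$. We put $\|W\|^2=\sum|W_\nu|^2$ and $J_\rho=\{\kappa\in\R:|\kappa|\ge\rho\}$.

\section{Formal invariants and symbols of periodic operators}

\subsection{Exact and formal invariants}

All differential operators are of the form $\sum_{j=0}^N c_j(t,x)D^j$ with $c_j\in C^\infty(\T)$. They are {\em monic} if $c_N=1$.

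\noindent{\bf Definition 1.1.1}

{\em A potential $V\in C^\infty(\T,\R)$ is {\em finite-gap} if, for every sufficiently large $N$, some monic differential operator of order $N$ commutes with $\DD_V$.}

Adding a function of $t$ to $V$ does not change the invariants, so we may restrict to potentials of zero mean. The next statement is classical (see \cite{Kri89,Dic}). We include the proof because the coefficients have to be periodic.

\noindent{\bf Proposition 1.1.2}

{\em Let $V$ have zero mean.
\begin{enumerate}
\item For every $j\ge1$ there is a monic differential operator $B_j$ of order $j$ such that $[\DD_V,B_j]$ is the multiplication by a function of zero mean.
\item Any two exact invariants of $\DD_V$ commute.
\end{enumerate}}

\noindent{\bf Proof.} We look for a formal pseudo-differential operator $\Phi=\sum_{j\ge0}\phi_jD^{-j}$, with $\phi_0=1$ and $\phi_j\in C^\infty(\T)$, and for constants $e_l$ such that
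$$\Phi^{-1}\DD_V\Phi=\DD_0-\sum_{l\ge1}e_lD^{-l}.$$
This amounts to the equations
$$2\II\partial_x\phi_{j+1}+(\II\partial_t+\partial_x^2-V)\phi_j+\sum_{l=1}^je_l\phi_{j-l}=0\qquad(j\ge0).$$
The $j$-th equation determines $\phi_{j+1}$ up to a function of $t$, provided its $x$-average holds. For $j=0$ it does, because $V$ has zero mean. For $j\ge1$ the averaged equation reads $\II c_j'+e_j=(\mbox{known function of }t)$, where $c_j$ is the $x$-average of $\phi_j$. It has a periodic solution for a suitable $e_j$. So $\Phi$ exists.

1. The operator $L=\Phi D\Phi^{-1}$ commutes with $\DD_V$. Write $L^j=B_j+r_jD^{-1}+\cdots$, where $B_j$ is differential. Then $[\DD_V,B_j]=-2\II\partial_xr_j+O(D^{-1})$. The left-hand side is differential, so the terms of negative order vanish.

2. If $I$ is an invariant, then $\Phi^{-1}I\Phi=\sum_pc_pD^p$ commutes with $\DD_0-\sum e_lD^{-l}$. Suppose $c_p$ is its highest non-constant coefficient. The terms of orders $p+1$ and $p$ in the commutator give $\partial_xc_p=0$ and $\partial_tc_p+2\partial_xc_{p-1}=0$. Averaging in $x$ shows that $c_p$ is constant, a contradiction. Hence all invariants are series in $L$ with constant coefficients. \eop

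The invariants of a finite-gap potential thus form a commutative ring containing operators of coprime orders. By the theorem of Burchnall and Chaundy \cite{BurCha}, two such operators satisfy a polynomial relation, which defines an algebraic curve. So Definition 1.1.1 describes the algebro-geometric potentials of rank one of \cite{Kri77}, singular curves being allowed.

\noindent{\bf Definition 1.1.3}

{\em Let $\WW(V)$ be the complex vector space of functions $W\in C^\infty(\T)$ of zero mean such that $W=[\DD_V,B]$ for some differential operator $B$.}

For real $V$, taking adjoints shows that $\WW(V)$ is stable under complex conjugation.

\noindent{\bf Corollary 1.1.4}

{\em If $V$ has zero mean and $\WW(V)$ is finite-dimensional, then $V$ is finite-gap.}

\noindent{\bf Proof.} For some $N_0$, all the functions $[\DD_V,B_N]$ lie in the span of those with $N\le N_0$. Hence for every $N>N_0$ some operator $B_N+\sum_{j\le N_0}c_jB_j$ is an invariant. \eop

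\subsection{Symbols}

A {\em symbol} is a family $A=(a_\nu)_{\nu\in\Z^2}$ of functions of the momentum $k$. It stands for the operator $\sum_\nu\ee_\nu a_\nu(D)$. Potentials are the symbols which do not depend on $k$. Products, adjoints and commutators with $\DD_0$ are given by
\begin{equation}\label{calc}
(AB)_\nu(k)=\sum_{\nu'+\nu''=\nu}a_{\nu'}(k+n'')\,b_{\nu''}(k),\qquad (A^*)_\nu(k)=\overline{a_{-\nu}(\bar k+n)},
\end{equation}
\begin{equation}
[\DD_0,A]_\nu=d_\nu a_\nu,\qquad d_\nu(k):=m\omega-n^2-2nk.
\end{equation}
For $n\ne0$ the zero of $d_\nu$ is the point $k_\nu$ of (\ref{res}). One has
$$d_{\nu'+\nu''}(k)=d_{\nu'}(k+n'')+d_{\nu''}(k),\qquad d_{-\nu}(k+n)=-d_\nu(k).$$
Hence $[\DD_V,\cdot]$ is a derivation, and $[\DD_V,A]^*=-[\DD_V,A^*]$ for real $V$. We take these formulas as definitions. The product also makes sense for symbols defined only on a horizontal line of the complex $k$-plane.

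\noindent{\bf Definition 1.2.1 (norms)}

{\em For a symbol holomorphic in the strip $|\Im k|<\eta$, and for $J\subset\R$, set
$$|A|_\eta=\sum_\nu e^{\eta|\nu|}\sup_{|\Im k|<\eta}|a_\nu(k)|,$$
$$\|A\|_{\eta,J}=\sum_\nu e^{\eta|\nu|}\sup_{|\tau|<\eta}\Big(\|a_\nu(\cdot+\II\tau)\|_{L^\infty(J)}+\|a_\nu(\cdot+\II\tau)\|_{L^2(J)}\Big),$$
and $\|A\|_\eta=\|A\|_{\eta,\R}$. For a smooth symbol on the real line set
$$[A]_p=\sum_\nu(1+|\nu|)^p\max_{q\le p}\sup_{k\in\R}|\partial_k^qa_\nu(k)|.$$}

The norms $|\cdot|_\eta$ and $\|\cdot\|_\eta$ are invariant under $A\mapsto A^*$, and
$$|A|_\eta\le\|A\|_\eta,\qquad|AB|_\eta\le|A|_\eta|B|_\eta,\qquad\|AB\|_\eta,\ \|BA\|_\eta\le\|A\|_\eta|B|_\eta.$$
For $\eta\le1$, Cauchy's estimates give $[A]_p\le C_p\eta^{-2p}|A|_\eta$.

\noindent{\bf Lemma 1.2.2}

{\em Let $N^*=-N$ and $\|N\|_\eta\le1$. Let $V,W$ be real potentials, and assume that $|V|_\eta$, $|W|_\eta$ and $|[\DD_V,N]|_\eta$ are finite. Then $e^N$ is unitary and
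$$e^{-N}\DD_{V+W}\,e^{N}=\DD_V+[\DD_V,N]-W+Q,\qquad\|Q\|_\eta\le C\|N\|_\eta\big(|[\DD_V,N]|_\eta+|W|_\eta\big).$$}

\noindent{\bf Proof.} We have $e^{-N}\DD_Ve^N=\DD_V+\int_0^1e^{-sN}[\DD_V,N]e^{sN}ds$. Now apply the identity $e^{-sN}Xe^{sN}-X=\int_0^se^{-uN}[X,N]e^{uN}du$ to $X=[\DD_V,N]$ and to $X=W$. \eop

Let $Z=(z_\nu)$ be a self-adjoint symbol. We always write
$$Z=e(D)+Z^\circ,\qquad e:=z_0,$$
so that $e$ is real on $\R$. For each $k$ we define an operator on sequences $u=(u_\nu)$ by
\begin{equation}\label{defK}
(\KK(k)u)_\nu=\big(d_\nu(k)+e(k)-e(k+n)\big)u_\nu-\sum_{\nu'\neq\nu}z_{\nu-\nu'}(k+n')\,u_{\nu'}.
\end{equation}
It is symmetric for real $k$. By (\ref{calc}), any symbol $Y$, viewed as a vector $y(k)=(y_\nu(k))_\nu$, satisfies
\begin{equation}\label{comK}
[\DD_0-Z,Y]_\nu(k)=(\KK(k)y(k))_\nu+(YZ^\circ)_\nu(k).
\end{equation}
We shall often use the Schur test: a matrix whose entries are bounded by $\zeta_{\nu-\nu'}$ has norm at most $\sum_\nu\zeta_\nu$ on $\ell^2(\Z^2)$.

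\section{A normal form at large momenta}

\subsection{Statement of the problem and first approximation}

We fix a real trigonometric polynomial $V^0$ of zero mean and set
$$M=2+2\sum_\nu(1+|\nu|)e^{|\nu|}|V^0_\nu|.$$
In this section the constants $c$, $C$, $C_p$ depend only on $V^0$, $\omega$ and $p$.

\noindent{\bf Theorem 2.1.1}

{\em For every sufficiently large $R$ there exist a smooth real potential $V$ of zero mean, a unitary symbol $\Omega$ and a self-adjoint symbol $Z$, with $[\Omega]_p+[Z]_p<\infty$ for all $p$, such that
\begin{equation}\label{conj}
\Omega^*\DD_V\Omega=\DD_0-Z
\end{equation}
and:
\begin{enumerate}
\item for $\nu\ne0$, $z_\nu(k)=0$ unless $|k|\le2R$ and $|k+n|\le2R$;
\item $\|V-V^0\|_{C^p}+[\Omega-1]_p\le C_pR^{-1/5}$ for every $p$;
\item $[Z]_0\le M$ and $[\partial_kZ]_0\le1/4$.
\end{enumerate}}

Equation (\ref{conj}) means $[\DD_0,\Omega]=V\Omega-\Omega Z$. We construct the solution as a limit of approximate ones.

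\noindent{\bf Definition 2.1.2}

{\em Let $0<\eta\le1\le\rho$ and $\eps>0$. Consider a real potential $V$ of zero mean, a unitary symbol $\Omega$ and a self-adjoint symbol $Z$ satisfying (\ref{conj}). The triple $(V,\Omega,Z)$ is {\em $(\eta,\rho,\eps)$-admissible} if
\begin{equation}\label{adm1}
|V|_\eta\le M,\quad|\Omega|_\eta\le2,\quad\sum_\nu(1+|\nu|)e^{\eta|\nu|}\sup_{|\Im k|<\eta}|z_\nu(k)|\le M,\quad|\partial_kZ|_\eta\le\frac14,
\end{equation}
and
\begin{equation}\label{adm2}
\|Z^\circ\|_{\eta,J_\rho}\le\eps.
\end{equation}}

Since $Z=Z^*$, condition (\ref{adm2}) controls the rows of $Z^\circ$ as well as its columns. Namely, there are numbers $\zeta_\nu$ ($\nu\ne0$) with $\sum e^{\eta|\nu|}\zeta_\nu\le2\eps$ such that, for $|\Im k|<\eta$,
\begin{equation}\label{rows}
|z_\nu(k)|\le\zeta_\nu\qquad\mbox{if }\ \Re k\in J_\rho\ \mbox{ or }\ \Re k+n\in J_\rho.
\end{equation}

\noindent{\bf Lemma 2.1.3}

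{\em For $R$ large there is a $(1,R,R^{-1/5})$-admissible triple $(V^0,\Omega,Z)$ with $|\Omega-1|_1\le R^{-1/5}$. The four inequalities (\ref{adm1}) hold for it with a margin of at least $1/8$.}

\noindent{\bf Proof.} Define symbols $N$ and $Z^0$ by
$$N_\nu=V^0_\nu\,\frac{1-e^{-d_\nu^2/R}}{d_\nu},\qquad Z^0_\nu=V^0_\nu\,e^{-d_\nu^2/R}.$$
They are entire in $k$, and satisfy $N^*=-N$ and $[\DD_0,N]=V^0-Z^0$. Only finitely many $\nu$ occur, all with $n\neq0$, so $\Im d_\nu$ is bounded on the strip $|\Im k|<2$. On this strip
$$|N_\nu|\le\frac{C}{R^{1/2}+|d_\nu|},\qquad|Z^0_\nu|\le2|V_\nu^0|,\qquad|\partial_kZ^0_\nu|\le CR^{-1/2}.$$
In particular $\|N\|_2\le CR^{-1/4}$. For $|\Re k|\ge R$ we also have $|\Re d_\nu|\ge|\Re k|$, hence $|Z_\nu^0(k)|\le Ce^{-|\Re k|}$. Put $\Omega=e^N$. Lemma 1.2.2, with $V=0$ and $W=V^0$, gives (\ref{conj}) with $Z=Z^0-Q$ and $\|Q\|_2\le CR^{-1/4}$. All the assertions follow. \eop

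\subsection{The linearized equation off the real axis}

In sections 2.2 and 2.3 the triple $(V,\Omega,Z)$ is $(\eta,\rho,\eps)$-admissible, with $\eps\le1$. Put $\eta'=\eta/(8M)$ and let $L_\pm$ be the lines $\Im k=\pm\eta/2$. For a symbol defined on $L_\pm$ set
$$\|Y\|_\pm=\sum_\nu e^{\eta'|\nu|}\|y_\nu\|_{L^2(L_\pm)}.$$
By (\ref{calc}), multiplication on either side by a symbol $B$ increases this norm by a factor at most $|B|_\eta$.

\noindent{\bf Lemma 2.2.1}

{\em Let $F=(f_\nu)$ satisfy $f_0=0$, $\|F\|_\eta\le C\eps$ and $\|F\|_{\eta,\R\setminus J_\rho}\le C\eps^2$. Then there are symbols $Y^\pm$, $E^\pm$ on $L_\pm$ such that
$$[\DD_0-Z,Y^\pm]=F+E^\pm,\qquad\|Y^\pm\|_\pm\le C\eta^{-2}\eps,\qquad\|E^\pm\|_\pm\le C\eta^{-2}\eps^2.$$}

\noindent{\bf Proof.} Let $\sigma=2\eta'$, and let $\ell^2_\sigma$ be the space of sequences with norm $\|(e^{\sigma|\nu|}u_\nu)\|_{\ell^2}$. Fix $k=\kappa+\II\tau$ with $\kappa\in J_\rho$ and $|\tau|=\eta/2$.

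{\em Decoupling.} Let $\KK^\flat(k)$ be obtained from $\KK(k)$ by deleting the off-diagonal entries $(\nu,\nu')$ for which $\kappa n\ge0$ or $\kappa n'\ge0$. For these entries $\kappa+n$ or $\kappa+n'$ lies in $J_\rho$. By (\ref{rows}) and the Schur test,
\begin{equation}\label{flat}
\|\KK(k)-\KK^\flat(k)\|_{\ell^2_\sigma\to\ell^2_\sigma}\le2\eps.
\end{equation}
The operator $\KK^\flat(k)$ is block diagonal, with blocks $n=0$, $n>0$ and $n<0$.

{\em Inversion.} On the block $n=0$ it is the multiplication by $m\omega$, which is invertible on sequences with $u_0=0$.

On each of the other two blocks write $\KK^\flat(k)=d(k)+H(k)$, where $d(k)$ is the multiplication by $d_\nu(k)$. The operator $H(\kappa)$ is bounded and self-adjoint on $\ell^2$. The numbers $\Im d_\nu(k)=-2n\tau$ have a fixed sign on the block and modulus at least $2|\tau|$. Considering the numerical ranges of $d(k)+H(\kappa)$ and of its adjoint, we see that this operator is invertible, with inverse of norm at most $1/(2|\tau|)$.

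Next, $\|H(k)-H(\kappa)\|\le2|\tau|\,|\partial_kZ|_\eta\le|\tau|/2$. Conjugation by the weight $e^{\sigma|\nu|}$ does not change $d(k)$. It changes $H(k)$ by an operator of norm at most $\sigma M=|\tau|/2$, by (\ref{adm1}) and the inequality
$$|e^{\sigma(|\nu|-|\nu'|)}-1|\le\sigma|\nu-\nu'|e^{\sigma|\nu-\nu'|}.$$
A Neumann series now shows that $\KK^\flat(k)$ has an inverse of norm at most $1/|\tau|$ on $\ell^2_\sigma$, on both blocks.

{\em The solution.} For $k\in L_\pm$ put $y^\pm(k)=\KK^\flat(k)^{-1}f(k)$ if $\Re k\in J_\rho$, and $y^\pm(k)=0$ otherwise. Then $\|y^\pm\|_{L^2(L_\pm;\ell^2_\sigma)}\le C\eta^{-1}\eps$. The Cauchy-Schwarz inequality in $\nu$ gives $\|Y\|_\pm\le C\eta^{-1}\|y\|_{L^2(L_\pm;\ell^2_\sigma)}$, whence the bound on $Y^\pm$. By (\ref{comK}),
$$E^\pm=(\KK-\KK^\flat)y^\pm-1_{\{\Re k\notin J_\rho\}}f+Y^\pm Z^\circ.$$
The first term has norm at most $C\eta^{-2}\eps^2$ by (\ref{flat}), and the second at most $C\eps^2$ by assumption. In the third, a product $y^\pm_{\nu'}(k+n'')z_{\nu''}(k)$ vanishes unless $\Re k+n''\in J_\rho$. So (\ref{rows}) bounds its norm by $2\eps\|Y^\pm\|_\pm$. \eop

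\subsection{Gluing the two solutions}

For $h^\pm\in L^2(L_\pm)$ and $k$ between the two lines, set
$$\CC(h^+,h^-)(k)=\frac1{2\pi\II}\int_{L_-}\frac{h^-(z)}{z-k}\,dz-\frac1{2\pi\II}\int_{L_+}\frac{h^+(z)}{z-k}\,dz,$$
both lines being oriented from left to right. We apply $\CC$ to symbols componentwise. The Cauchy-Schwarz inequality for the $L^\infty$ part of the norm, and Plancherel's theorem for the $L^2$ part, give
\begin{equation}\label{cauchy}
\|\CC(A^+,A^-)\|_{\eta'}\le C\eta^{-1/2}\big(\|A^+\|_++\|A^-\|_-\big).
\end{equation}
If $\|A\|_\eta<\infty$, then $\CC(A,A)=A$ by Cauchy's formula. In terms of kernels, $\CC(A^+,A^-)$ coincides with $A^+$ for $x>y$ and with $A^-$ for $x<y$; we shall not need this.

\noindent{\bf Lemma 2.3.1}

{\em Let $A^\pm$ be symbols on $L_\pm$, let $G^\pm=[\DD_V,A^\pm]$, and assume $\|A^\pm\|_\pm,\|G^\pm\|_\pm\le\alpha$. Then
$$[\DD_V,\CC(A^+,A^-)]=\CC(G^+,G^-)+w,$$
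where $w$ is a complex potential of zero mean with $|w|_{\eta'}\le C\eta^{-1/2}\alpha$.}

\noindent{\bf Proof.} The map $\CC$ commutes with integer shifts of $k$. By (\ref{calc}) it therefore commutes with left and right multiplication by $V$. The defect $w$ thus comes only from $\DD_0$:
$$w_\nu=d_\nu\,\CC(a^+_\nu,a^-_\nu)-\CC(d_\nu a_\nu^+,d_\nu a_\nu^-).$$
Here $\|[\DD_0,A^\pm]\|_\pm\le(1+2M)\alpha$. If $n=0$, then $d_\nu$ is constant and $w_\nu=0$. If $n\ne0$, then $d_\nu(k)-d_\nu(z)=2n(z-k)$, so that
$$w_\nu=\frac{n}{\pi\II}\Big(\int_{L_-}a^-_\nu(z)\,dz-\int_{L_+}a^+_\nu(z)\,dz\Big),$$
which does not depend on $k$. Since $k_\nu$ is real, $\|1/d_\nu\|_{L^2(L_\pm)}\le C|n|^{-1}\eta^{-1/2}$. Hence the integrals converge absolutely, and
$$|w_\nu|\le C\eta^{-1/2}\big(\|d_\nu a_\nu^+\|_{L^2(L_+)}+\|d_\nu a_\nu^-\|_{L^2(L_-)}\big).$$
It remains to sum over $\nu$. \eop

\subsection{The Newton iteration}

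\noindent{\bf Proposition 2.4.1}

{\em Let $(V,\Omega,Z)$ be $(\eta,\rho,\eps)$-admissible and $\delta>0$. Assume
\begin{equation}\label{small}
\eps\le c\eta^5,\qquad\sqrt\rho\;e^{-\delta/\eta}\le\eps^2,
\end{equation}
with $c$ small enough. Then there are a real potential $\tilde V$ of zero mean, a unitary symbol $\tilde\Omega$ and a self-adjoint symbol $\tilde Z$ satisfying (\ref{conj}), such that
$$|\tilde V-V|_{\eta'}+|\tilde\Omega-\Omega|_{\eta'}+|\tilde Z-Z|_{\eta'}\le C\eta^{-3}\eps,\qquad\|\tilde Z^\circ\|_{\eta',J_{\rho+2\delta}}\le C\eta^{-5}\eps^2.$$}

\noindent{\bf Proof.} {\em The part to be removed.} Let $a=\rho+\delta$ and
$$\beta(k)=\frac1{1+e^{(a-k)/\eta}}+\frac1{1+e^{(a+k)/\eta}}.$$
For $|\Im k|<\eta$ both exponentials have positive real part. Hence $|\beta|\le2$ on the strip, and
$$|\beta(k)|\le2e^{-\delta/\eta}\ \ \mbox{ if }|\Re k|\le\rho,\qquad|1-\beta(k)|\le2e^{-\delta/\eta}\ \ \mbox{ if }|\Re k|\ge\rho+2\delta.$$
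Write $\beta$ also for the self-adjoint symbol $\beta(D)$, and set
$$F=(1-\tfrac12\beta)Z^\circ\beta,\qquad P=F+F^*=Z^\circ-(1-\beta)Z^\circ(1-\beta).$$
Then $f_0=0$ and $|f_\nu(k)|\le2|z_\nu(k)\beta(k)|$. Therefore $\|F\|_{\eta,J_\rho}\le4\eps$ and
$$\|F\|_{\eta,\R\setminus J_\rho}\le C\sqrt\rho\,e^{-\delta/\eta}\le C\eps^2.$$

{\em The linearized equation.} Take $Y^\pm,E^\pm$ from Lemma 2.2.1 and put $A^\pm=\Omega Y^\pm\Omega^*$. By (\ref{conj}),
$$[\DD_V,A^\pm]=\Omega F\Omega^*+\Omega E^\pm\Omega^*.$$
Let $A=\CC(A^+,A^-)$ and $G=\CC(\Omega E^+\Omega^*,\Omega E^-\Omega^*)$. Since $\|\Omega F\Omega^*\|_\eta<\infty$, Lemma 2.3.1 and (\ref{cauchy}) give
$$[\DD_V,A]=\Omega F\Omega^*+G+w,\qquad\|A\|_{\eta'}+|w|_{\eta'}\le C\eta^{-5/2}\eps,\qquad\|G\|_{\eta'}\le C\eta^{-5/2}\eps^2.$$
Put $N=A-A^*$ and $W=w+\bar w$. Adding the last equation to its adjoint, we get
$$[\DD_V,N]-W=\Omega P\Omega^*+G+G^*.$$

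{\em The new triple.} Set $\tilde V=V+W$ and $\tilde\Omega=e^N\Omega$. By (\ref{small}) we have $\|N\|_{\eta'}\le1$. Lemma 1.2.2 gives $\tilde\Omega^*\DD_{\tilde V}\tilde\Omega=\DD_0-\tilde Z$ with
$$\tilde Z=Z-P-\Omega^*(G+G^*+Q)\Omega,\qquad\|G+G^*+Q\|_{\eta'}\le C\eta^{-5}\eps^2.$$
The first estimate follows, using (\ref{small}). For the second, note that
$$Z-P=e(D)+(1-\beta)Z^\circ(1-\beta),$$
and that the last term has norm at most $6e^{-\delta/\eta}\eps\le C\eps^2$ over $J_{\rho+2\delta}$. \eop

\noindent{\bf Proof of Theorem 2.1.1.} For $j\ge0$ put
$$\eta_j=(16M)^{-j},\qquad\eps_j=R^{-\frac15(3/2)^j},\qquad\rho_j=(2-2^{-j})R,\qquad\delta_j=2^{-j-2}R.$$
Then $\eta_{j+1}=\eta_j'/2$, $\rho_{j+1}=\rho_j+2\delta_j$ and $\delta_j/\eta_j\ge8^jR/4$. If $R$ is large, then for all $j$ the conditions (\ref{small}) hold and $C\eta_j^{-5}\eps_j^2\le\eps_{j+1}$. Moreover
\begin{equation}\label{sum}
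\sum_{j\ge0}\eta_j^{-p}\eps_j\le C_pR^{-1/5}\qquad\mbox{for every }p.
\end{equation}

Start from the triple of Lemma 2.1.3 and apply Proposition 2.4.1 repeatedly. By Cauchy's estimates, the $j$-th step increases the left-hand sides of (\ref{adm1}), now taken with $\eta_{j+1}$, by at most $C\eta_j^{-4}\eps_j$. By (\ref{sum}) the total increase stays below the margin $1/8$ when $R$ is large. So the $j$-th triple is $(\eta_j,\rho_j,\eps_j)$-admissible for every $j$.

The increments at step $j$ are at most $C_p\eta_j^{-2p-3}\eps_j$ in the norm $[\,\cdot\,]_p$. Hence the triples converge in all these norms. The limit satisfies (\ref{conj}) and assertions 2 and 3. Since $\rho_j\le2R$ and $\eps_j\to0$, assertion 1 follows from (\ref{rows}). \eop

\section{Exact invariants of the operators in normal form}

Let $(V,\Omega,Z)$ be given by Theorem 2.1.1, with $R$ large and now fixed. The momentum $k$ is real throughout this section, and $C_R$ denotes constants which may also depend on $R$. We show that an element of $\WW(V)$ is determined by finitely many of its Fourier coefficients.

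\subsection{An a priori estimate}

Let $W=[\DD_V,B]\in\WW(V)$, and let $b=(b_\nu)$ be the symbol of $\Omega^*B\Omega$. The $b_\nu(k)$ are smooth. Together with their derivatives they decrease rapidly in $\nu$, locally uniformly in $k$. Write $\Omega^*W\Omega=W+S$, with $S=(s_\nu)$.

Since $S=(\Omega^*-1)W\Omega+W(\Omega-1)$, Young's convolution inequality and Theorem 2.1.1 (2) give
\begin{equation}\label{sest}
\Big(\sum_\nu\max_{q\le2}\sup_k|\partial_k^qs_\nu(k)|^2\Big)^{1/2}\le CR^{-1/5}\|W\|\le\frac18\|W\|.
\end{equation}
We have $[\DD_0-Z,\Omega^*B\Omega]=W+S$. By Theorem 2.1.1 (1), the last term of (\ref{comK}) vanishes for $|k|>2R$. Therefore
\begin{equation}\label{onshell}
(\KK(k)b(k))_\nu=W_\nu+s_\nu(k)\qquad(|k|>2R).
\end{equation}
Nothing is known about the size of $B$. We can nevertheless estimate the components of $b$ on which $Z^\circ$ acts. Fix a real function $\gamma\in C_0^\infty(-3R,3R)$ equal to $1$ on $[-2R,2R]$, and put $u_\nu(k)=\gamma(k+n)b_\nu(k)$.

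\noindent{\bf Lemma 3.1.1}

{\em For every $K\ge6R$,
$$\Big(\sum_\nu\sup_{|k|\ge K+1}|u_\nu(k)|^2\Big)^{1/2}\le\frac{C_R}{K}\,\|W\|.$$}

\noindent{\bf Proof.} We treat $k>0$; for $k<0$ only the sign in (\ref{pos}) changes. Primes denote derivatives in $k$, and unmarked norms of vector-valued functions are those of $L^2(\R;\ell^2)$.

Let $K'>K$. Let $\varphi$ be smooth, supported in $[K,K'+2]$ and equal to $1$ on $[K+1,K'+1]$, with $C^2$-norm bounded independently of $K$ and $K'$. Put $v=\varphi u$ and $h=\KK v$. By Theorem 2.1.1 (1), $\KK(k)$ commutes with the multiplication by $\gamma(k+n)$. So (\ref{onshell}) gives
$$h_\nu(k)=\varphi(k)\gamma(k+n)\big(W_\nu+s_\nu(k)\big).$$
Each $h_\nu$ is supported in an interval of length $6R$. With (\ref{sest}) this yields
$$\|h'\|+\|h''\|\le C_R\|W\|.$$

The vectors $v(k)$ and $v'(k)$ are supported on indices with $-n\ge k-3R\ge K/2$. By (\ref{defK}) and Theorem 2.1.1 (3), $\KK'(k)$ is the multiplication by $-2n$ plus an operator of norm at most $1/2$. Hence
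\begin{equation}\label{pos}
\langle\KK'g,g\rangle\ge\frac K2\|g\|^2\qquad\mbox{for }g=v\mbox{ and }g=v'.
\end{equation}
Also $\KK''(k)$ is bounded, uniformly in $k$.

As $\KK(k)$ is symmetric and $g$ has compact support, two integrations by parts give
$$\langle\KK'g,g\rangle=-2\Re\langle\KK g,g'\rangle=2\Re\langle(\KK g)',g\rangle.$$
For $g=v$ this reads $\langle\KK'v,v\rangle=2\Re\langle h',v\rangle$. For $g=v'$ we have $(\KK v')'=h''-\KK''v-\KK'v'$, so it reads
$$3\langle\KK'v',v'\rangle=2\Re\langle h''-\KK''v,v'\rangle.$$
By (\ref{pos}), these two identities give $\|v\|+\|v'\|\le C_RK^{-1}\|W\|$. Finally $\sup|v_\nu|^2\le\|v_\nu\|_{L^2}^2+\|v_\nu'\|_{L^2}^2$. Sum over $\nu$ and let $K'\to\infty$. \eop

\subsection{The finite-gap property}

\noindent{\bf Theorem 3.2.1}

{\em For $R$ large, the potential $V$ of Theorem 2.1.1 satisfies $\dim\WW(V)<\infty$. In particular it is finite-gap.}

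\noindent{\bf Proof.} Let $W\in\WW(V)$ and $K\ge6R$. By (\ref{defK}), (\ref{onshell}) and Theorem 2.1.1 (1), we have for $|k|>2R$
$$\big(d_\nu(k)+e(k)-e(k+n)\big)b_\nu(k)=W_\nu+s_\nu(k)+\sum_{\nu'\neq\nu}z_{\nu-\nu'}(k+n')\,u_{\nu'}(k).$$
Let $n\ne0$. The factor in front of $b_\nu$ is real and continuous. Since $|e|\le M$ and $d_\nu(k)=-2n(k-k_\nu)$, it vanishes at some point within distance $M$ of $k_\nu$.

Let $\Lambda$ be the set of all $\nu$ with $n\neq0$ and $|k_\nu|\ge K+M+1$. For $\nu\in\Lambda$, evaluating at that point gives
$$|W_\nu|\le\sup|s_\nu|+\sum_{\nu'\ne\nu}\sup|z_{\nu-\nu'}|\,\sup_{|k|\ge K+1}|u_{\nu'}(k)|.$$
By (\ref{sest}), Lemma 3.1.1 and Young's inequality,
$$\Big(\sum_{\nu\in\Lambda}|W_\nu|^2\Big)^{1/2}\le\Big(\frac18+\frac{MC_R}K\Big)\|W\|\le\frac14\|W\|,$$
once $K$ is fixed large enough, independently of $W$. Applying this to $\bar W\in\WW(V)$, we get the same bound for the sum over $-\Lambda$.

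Let $\Lambda_0$ be the set of all $\nu$ with $n\ne0$ which lie neither in $\Lambda$ nor in $-\Lambda$. Since
$$k_{-\nu}-k_\nu=n,\qquad k_{-\nu}+k_\nu=\frac{m\omega}n,$$
both $n$ and $m$ are bounded on $\Lambda_0$. So $\Lambda_0$ is finite. As $W$ has zero mean,
$$\|W\|^2\le\sum_{\nu\in\Lambda_0}|W_\nu|^2+\frac18\|W\|^2.$$
Thus $W\mapsto(W_\nu)_{\nu\in\Lambda_0}$ is injective on $\WW(V)$. The last assertion is Corollary 1.1.4. \eop

\noindent{\bf Proof of the Main Theorem.} Subtracting a function of $t$, it suffices to approximate potentials of zero mean. Truncating the Fourier series, it suffices to approximate a real trigonometric polynomial $V^0$ of zero mean. The potentials of Theorem 2.1.1 converge to $V^0$ in $C^\infty(\T)$ as $R\to\infty$, and they are finite-gap by Theorem 3.2.1. \eop

\section{Monodromy of finite-gap operators}

Denote by $U(t)$ the propagator of the equation $\DD_V\psi=0$ from time $0$ to time $t$, so that $U(T)$ is the monodromy operator. For $\kappa\in\R$, let $H^s_\kappa$ be the Sobolev space of functions with $\psi(x+2\pi)=e^{2\pi\II\kappa}\psi(x)$. The case $\kappa=0$ is that of the circle.

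\noindent{\bf Corollary 4.1}

{\em For every $T>0$ there is a dense set of potentials in $C^\infty(\T,\R)$ such that, for all $\kappa\in\R$:
\begin{enumerate}
\item $U(T)$ has an orthonormal basis of smooth eigenfunctions in $H^0_\kappa$;
\item $\sup_{t\in\R}\|U(t)\|_{H_\kappa^s\to H_\kappa^s}<\infty$ for every $s\ge0$.
\end{enumerate}}

\noindent{\bf Proof.} Let $V$ be finite-gap, and let $I$ be a monic invariant of large order $N$. Replacing it by $\frac12(I+I^*)$, we may assume that $I$ is symmetric. Each $I(t)$ is then elliptic and self-adjoint with domain $H_\kappa^N$, and $I(t)U(t)=U(t)I(0)$.

In particular $U(T)$ preserves the eigenspaces of $I(0)$. These are finite-dimensional and consist of smooth functions, which proves 1. Moreover $\|I(t)U(t)\psi\|_{L^2}$ is constant. By periodicity, the norms $\|I(t)\psi\|_{L^2}+\|\psi\|_{L^2}$ are uniformly equivalent to that of $H^N_\kappa$. This proves 2 for $s=N$, and the general case follows by interpolation. \eop

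On the line, the normal form gives the monodromy as a multiplication operator up to a part with bounded momenta. This is the analogue of the formulas of \cite{Unt} for quadratic potentials.

\noindent{\bf Proposition 4.2}

{\em Let $(V,\Omega,Z)$ be as in Theorem 2.1.1. The monodromy operator on $L^2(\R)$ is unitarily equivalent to the direct sum of:
\begin{enumerate}
\item the multiplication by $e^{-\II T(k^2+e(k))}$ on $L^2(J_{2R},dk)$;
\item a direct integral, over $\kappa\in[0,1)$, of unitary matrices of size at most $4R+1$.
\end{enumerate}}

\noindent{\bf Proof.} The operators $\Omega(t)$ are unitary on $L^2(\R)$ and periodic in $t$. They preserve all Sobolev spaces. By (\ref{conj}), $\psi=\Omega\chi$ solves $\DD_V\psi=0$ if and only if $\II\partial_t\chi=(D^2+Z(t))\chi$. On the momenta $|k|>2R$ the operator $Z(t)$ equals $e(D)$. On the remaining ones it couples $k$ only to the points of $(k+\Z)\cap[-2R,2R]$. \eop

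We finally return to the space ${\cal S}^{aff}$ of \cite{Unt}, which consists of the operators $-2\II\partial_\theta-\partial_x^2+V(\theta,x)$. We take $V$ smooth, real and $2\pi$-periodic in $\theta$, with no condition on its behaviour in $x\in\R$.

\noindent{\bf Corollary 4.3}

{\em The operators which have a monic exact invariant of positive order, $2\pi$-periodic in $\theta$, are dense in ${\cal S}^{aff}$ for the topology of $C^\infty$-convergence of the potentials on compact sets.}

\noindent{\bf Proof.} Given a compact set, cut $V$ off outside a neighbourhood of it, and make the result periodic in $x$ with a large period $2\pi\lambda$. The substitution $(\theta,x)\to(2\lambda^2t,\lambda x)$ turns the operator into a constant multiple of some $\DD_{\tilde V}$, with $T=\pi/\lambda^2$. The Main Theorem applies, since it holds for every $T$. \eop

\end{document}
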